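\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[a4paper, hmargin=2cm, vmargin={3cm, 3cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\sd}{\mathsf d}
\newcommand{\sm}{\mathsf m}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sh}{\mathsf h}
\newcommand{\se}{\mathsf e}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sW}{\mathsf W}
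\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\title{Mass gap for non-abelian lattice Higgs theory:\\ the case of fixed Higgs coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the lattice Yang--Mills--Higgs model with complete breakdown of symmetry, in dimensions three and four, for an arbitrary compact connected gauge group. We prove that once the Higgs coupling $\alpha$ exceeds a fixed constant, the model has a mass gap for \emph{every} inverse gauge coupling $\beta\ge0$, and local expectations depend smoothly on the couplings. The gap is asymptotic to the classical vector boson mass $\sqrt{\alpha/\beta}$ whenever $\alpha\to\infty$ and $\alpha/\beta\to0$. This establishes the massive Higgs phase of the Fradkin--Shenker diagram all the way to the edge $\beta=\infty$. Earlier weak coupling results required $\alpha\ge C\beta$ (Osterwalder and Seiler) or, for U(1), $\alpha\ge\beta/\log\beta$ (Chatterjee and Yakir). The proof is an induction on scales for torus partition functions and uses no cluster expansion.
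\end{abstract}

\section{Introduction}

Let $d\in\{3,4\}$, let $G\subset{\rm U}(N)$ be a compact connected Lie group of dimension $D\ge1$, and let $\La=\prod_{\mu=0}^{d-1}\bZ/n_\mu\bZ$ be a discrete torus. A configuration assigns a matrix $U_{xy}=U_{yx}^{-1}\in G$ to each oriented edge. We write $U(\gamma)$ for the ordered product along a path $\gamma$, and $U_p$ for the product around a plaquette $p$. The \emph{Yang--Mills--Higgs measure} is
\begin{equation}\label{eq:model}
{\rm d}\mu_\La=\frac1Z\,e^{-\mathcal H(U)}\prod_e{\rm d}U_e\,,\qquad
\mathcal H(U)=\frac\beta2\sum_p|U_p-1|^2+\frac\alpha2\sum_e|U_e-1|^2\,,
\end{equation}
where ${\rm d}U_e$ is normalized Haar measure and $|\cdot|$ is the Hilbert--Schmidt norm. It describes a gauge field $V$ with the Wilson action, coupled to a $G$-valued Higgs field $\phi$, in the gauge invariant variables $U_{xy}=\phi_x^*V_{xy}\phi_y$. For $G={\rm U}(1)$ this is the model of~\cite{CY}. For $G={\rm SU}(2)$ it is the usual lattice model of a fundamental Higgs field of fixed length.

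The quadratic part of $\mathcal H$ at $U\equiv1$ is the action of a Proca field with mass
\[
\sm=\sqrt{\alpha/\beta}\,.
\]
(The parameter $m$ of~\cite{CY} is $\sm^2$.) If $\beta\to\infty$ with $\alpha$ fixed, the gauge field freezes. What remains is a $G$-valued spin model at inverse temperature $\alpha$, which for large $\alpha$ is ordered and has massless Goldstone modes. The Higgs mechanism asserts that an arbitrarily weak gauge coupling makes all of these modes massive. Accordingly, in the phase diagram of Fradkin and Shenker~\cite{FS}, the massive phase reaches the edge $\beta=\infty$ at finite values of $\alpha$. We prove this.

\subsection{Main result}

For a measure on configurations on $\bZ^d$, define its \emph{gap} as the supremum of all $M$ such that
\begin{equation}\label{eq:gap}
|\Cov(f,g)|\le e^{-Mr}\,\|f\|_{2}\,\|g\|_{2}
\end{equation}
for all directions $\mu$, all $r\ge0$, and all bounded local functions $f,g$ that depend on edges in $\{x_\mu\le0\}$ and $\{x_\mu\ge r\}$, respectively.

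\begin{theorem}\label{thm:main}
There exist $\alpha_0,c>0$, depending only on $d$ and $G$, such that the following hold.
\begin{enumerate}
\item[{\rm(1)}] For all $\alpha\ge\alpha_0$ and $\beta\ge0$, the measures~\eqref{eq:model} on cubic tori converge locally to a measure $\mu_{\alpha,\beta}$ as the side length tends to infinity. The expectation of any bounded local function under $\mu_{\alpha,\beta}$ is $C^\infty$ on $\{\alpha>\alpha_0,\ \beta>0\}$.
\item[{\rm(2)}] For all $\alpha\ge\alpha_0$ and $\beta\ge0$,
\[
\gap(\mu_{\alpha,\beta})\ge c\,\min\big\{1,\sqrt{\alpha/\beta}\big\}\,.
\]
\item[{\rm(3)}] If $\alpha\to\infty$ and $\alpha/\beta\to0$, at any rates, then $\gap(\mu_{\alpha,\beta})=(1+o(1))\sqrt{\alpha/\beta}$.
\end{enumerate}
\end{theorem}

\subsection{Related works}

Osterwalder and Seiler~\cite{OS} proved a mass gap for~\eqref{eq:model} when $\beta$ is small, and when $\alpha/\beta$ is large; see also~\cite{FS,SeilerBook}, and~\cite{SZZ} for a dynamical approach to strong coupling. For $G={\rm U}(1)$, Chatterjee and Yakir~\cite{CY} allowed any fixed ratio $\alpha/\beta$ for large $\beta$, and indicated how to reach $\alpha\ge\beta/\log\beta$. They asked how the threshold in $\alpha$ for a mass gap behaves as $\beta\to\infty$. Theorem~\ref{thm:main} shows that, for the periodic state in $d=3,4$, it stays bounded for every compact connected gauge group.

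Other abelian Higgs models were treated in~\cite{BIJB,Goswami,KK}. In the non-abelian case, Chatterjee~\cite{Chatterjee} (for SU(2)) and Rajasekaran, Yakir and Zhou~\cite{RYZ} (for general $G$) obtained the Proca field as a scaling limit when $\beta$ exceeds a large power of $1/\sm$. Those results concern the limiting field and do not give a gap for the lattice model.

When $\alpha$ is fixed and $\beta$ is huge, the model looks like a massless spin system on all scales up to $1/\sm$. A correlation volume then contains very many large field regions, and the measure is far from Gaussian in total variation. Already for the pure spin system, the known expansion for this situation is Balaban's renormalization group, developed in a long series of papers beginning with~\cite{BalabanLow}. We take a different route.

Our starting point is the box-doubling criterion for a mass gap in OpenAI's work on the planar O(4) model~\cite[Section~2]{OpenAI}; see Grover~\cite{Grover} for a version in higher dimensions. Lemma~\ref{lem:square} with $\eta=0$ and Lemma~\ref{lem:criterion} are that criterion. The new point is that it can be run through a massless range of scales, after the Gaussian modes are divided out. We also use some classical ideas. Lemma~\ref{lem:GD} is a nonlinear form of the Gaussian domination of Fr\"ohlich, Simon and Spencer~\cite{FSS}. The area bound in Lemma~\ref{lem:loops} is in the spirit of Seiler~\cite{SeilerArea}, the averaged parallel transports resemble those of Balaban~\cite{BalabanAvg}, and Claim~\ref{claim:dia} is the diamagnetic inequality of~\cite{BFS}.

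\subsection{Rough idea of the proof}

The partition function is the trace of a power of a transfer matrix, in each direction. Suppose that $\log Z$ is within $\eps$ of a multiple of the volume on all tori with sides $n$ or $2n$. Then each transfer matrix is nearly of rank one, and the error improves to $C\eps^2$ at the next scale. Iterating gives a gap.

For $n\ll1/\sm$ this hypothesis fails, because of the Goldstone modes and the gauge bosons. We therefore apply the argument to the ratio $R=Z/Z^{\sf G}$, where $Z^{\sf G}$ is the Proca partition function. The key observation is that \emph{$R$ is itself approximately the trace of a power of a positive operator}. To see this, we insert into the transfer matrix a weight which pins the lowest Fourier modes of the field. If these modes are approximately Gaussian, then the expectation of the weights cancels $Z^{\sf G}$. We obtain a recursion $\eps\mapsto C(\eps^2+\eta)$, where $\eta$ is the error in a central limit theorem. Errors do not accumulate in such a recursion, so a central limit theorem with no rate is enough.

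The central limit theorem has to be proved with no information on the decay of correlations. Reflection positivity gives an upper bound on the variance of the low modes, and integration by parts gives an upper bound on their Fisher information. The two bounds saturate the Cram\'er--Rao inequality, which forces Gaussian behavior.

There is one obstruction. On tori of volume below $\beta/\alpha^2$, the constant modes of a non-abelian gauge field are not Gaussian. On the other hand, on tori of volume much smaller than $\beta/\alpha$, the gauge field can be integrated out. These two thresholds differ by the large factor $\alpha$. So we run the induction for the spin model up to volume $\beta\alpha^{-3/2}$, switch to the gauge theory there, and continue up to side length $K/\sm$. At that scale $Z^{\sf G}$ satisfies the criterion too, and hence so does $Z$.

\begin{remark}
We use $d\ge3$ for long range order, and $d\le4$ to discard terms that are quadratic in holonomies; see~\eqref{eq:scales}. We make no claim in other dimensions, or about Gibbs states other than the periodic one.
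\end{remark}

\subsection{Notation and lattice terminology}

Matrices carry the real inner product $\langle A,B\rangle=\operatorname{Re}\tr(A^*B)$. We let $\Im$ be the orthogonal projection onto the Lie algebra $\g$, and $|G|$ the Riemannian volume of $G$. Since $\Im(A^*)=-\Im A$, the bilinear map $A\wedge B=\Im(A^*B)$ is antisymmetric. We write $\|\cdot\|$ for the unnormalized $\ell^2$ norm on the lattice, $\|\cdot\|_\infty$ for the supremum norm, and $\|\cdot\|_q$ for the norm in $L^q(\mu_\La)$.

The forward difference is $\partial_\mu$, the lattice exterior derivative is $\sd$, and its adjoint is $\sd^*$. For a momentum $p$ we set $[p]^2=\sum_\mu4\sin^2(p_\mu/2)$ and $\hat f(p)=\avg_{x\in\La}e^{-ip\cdot x}f(x)$, where $\avg$ denotes an average. A \emph{slice} is a set $\Sigma_t=\{x_0=t\}$, of cardinality $|\Sigma|$, and a \emph{slab} is the region between two slices. Edges and plaquettes are \emph{vertical} if they involve the direction $0$. Everything stated for the direction $0$ applies to the other directions as well. Configurations are extended periodically to $\bZ^d$.

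\emph{Dyadic} numbers are powers of two. In products such as $c^{|\La|}$, the positive number $c$ may depend on $\alpha$ and $\beta$, but not on the exponent. Constants in $\lesssim$ and $O(\cdot)$ never depend on $\alpha$, $\beta$ or the scale $n$.

\section{Setting up the induction on scales}\label{sec:induction}

\subsection{A condition ensuring a mass gap}\label{sec:transfer}

Given $U$, choose $\phi$ on $\Sigma_0$ uniformly at random. Extend it by $\phi_{x+e_0}=\phi_xU_{x,x+e_0}$, and put $V_{xy}=\phi_xU_{xy}\phi_y^*$. Then $V=1$ on vertical edges. Let $\sx_t$ be the restriction of $(V,\phi)$ to $\Sigma_t$. We view it as a point in a real Euclidean space of matrices, with squared norm $\beta\sum_e|V_e|^2+\alpha\sum_x|\phi_x|^2$. The process $(\sx_t)$ is stationary, and over one period its law is
\[
Z^{-1}\,T(\sx_0,\sx_1)\cdots T(\sx_{n_0-1},\sx_{n_0})\,\Pi(\sx_{n_0},\sx_0)\,,\qquad
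T(\sx,\sy)=v(\sx)\,e^{\langle\sx,\sy\rangle}\,v(\sy)\,.
\]
Here $v>0$ is continuous and gauge invariant, and $\Pi$ is the projection onto gauge invariant functions. The operator $T$ is positive and of trace class, it commutes with $\Pi$, and $Z=\tr(\Pi T^{n_0})$.

\begin{definition}
Let $R$ be a positive function of the side lengths $(n_\mu)$. Its \emph{defect} at scale $n$ is
\[
\Delta_R(n)=\inf_{f\in\mathbb R}\ \max_{(n_\mu)\in\{n,2n\}^d}\big|\log R-f|\La|\big|\,.
\]
We say that $R$ is \emph{$\eta$-tracial at scale $n$} if the following holds. For each $\mu$ and each choice of the other sides in $\{n,2n,4n\}$, there is a non-zero positive trace class operator $M$ with
\[
\big|\log R-\log\tr M^{n_\mu/n}\big|\le\eta\qquad\text{for }n_\mu\in\{n,2n,4n\}\,.
\]
\end{definition}

Note that $\Delta_{RR'}\le\Delta_R+\Delta_{R'}$, and that $Z$ is $0$-tracial at every scale.

\begin{lemma}\label{lem:square}
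There is $C_0=C_0(d)\ge1$ such that if $R$ is $\eta$-tracial at scale $n$ and $\eta,\Delta_R(n)\le1$, then
\[
\Delta_R(2n)\le C_0\big(\Delta_R(n)^2+\eta\big)\,.
\]
\end{lemma}

\begin{proof}
For a positive operator put $x(M)=2\log\tr M-\log\tr M^2\ge0$. Normalize the top eigenvalue to be $1$ and write $\tr M=1+s$. Then $\tr M^2\le1+\min\{s,s^2\}$, so
\begin{equation}\label{eq:purity}
s\le e^{x(M)}-1\,,\qquad x(M^2)\le2s^2\,.
\end{equation}
Let $\eps=\Delta_R(n)+\eta$. If $\log R=f|\La|+O(\eps)$ for $n_\mu\in\{n,2n\}$, with the other sides fixed, then~\eqref{eq:purity} gives
\begin{equation}\label{eq:double}
2\log R\big|_{n_\mu=2n}-\log R\big|_{n_\mu=4n}=O(\eps^2+\eta)\,.
\end{equation}
In particular, $\log R=f|\La|+O(\eps)$ for $n_\mu=4n$ as well. Treating the directions in turn, we get this on all of $\{n,2n,4n\}^d$. Hence~\eqref{eq:double} holds in every direction and for all values of the other sides. This bounds the defect at scale $2n$.
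\end{proof}

\begin{lemma}\label{lem:criterion}
Suppose that $C_0\Delta_Z(n)\le e^{-\kappa}$ for some $n$ and some $\kappa\ge1$. Then the limit $\mu_{\alpha,\beta}$ exists and has gap at least $\kappa/n$. Moreover, let $\ell=2^jn$ and let $f$ depend on a cube of side $\ell$. Then the expectation of $f$ on any cubic torus of side at least $2\ell$ is within $Ce^{-\kappa\ell/n}\|f\|_\infty$ of its limit.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:square}, $\Delta_Z(\ell)\le\eps:=e^{-\kappa\ell/n}$. Let $\bar T=\Pi T/\|\Pi T\|$, in any direction $\mu$. Suppose that $\log Z=f_0|\La|+O(\eps)$ for $n_\mu\in\{\ell,2\ell\}$. Then~\eqref{eq:purity} gives
\begin{equation}\label{eq:rankone}
\tr\bar T^{\,t}=1+O(\eps)\qquad\text{for all }t\ge\ell\,,
\end{equation}
and so $\log Z=f_0|\La|+O(\eps)$ for all $n_\mu\in[\ell,4\ell]$. Treating the directions in turn, we see that~\eqref{eq:rankone} holds in every direction, for all cross-sections with sides in $[\ell,4\ell]$.

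For $n_\mu\ge2\ell$, the expectation of $f$ is $\tr(T_f\bar T^{\,n_\mu-\ell})/\tr\bar T^{\,n_\mu}$, where the kernel of $T_f$ is bounded by that of $\|f\|_\infty\bar T^{\,\ell}$. By~\eqref{eq:rankone}, this is within $O(\eps)\|f\|_\infty$ of the expectation on the infinite cylinder with the same cross-section. Thus changing the sides one at a time within $[2\ell,4\ell]$ changes the expectation by $O(\eps)\|f\|_\infty$. Summing over the scales gives the convergence and its rate.

By~\eqref{eq:rankone}, the second eigenvalue of $\bar T$ is at most $(C\eps)^{1/\ell}$. So on the cylinder,~\eqref{eq:gap} holds along the axis with $M=\kappa/n-C/\ell$. Now let $\ell\to\infty$.
\end{proof}

\subsection{Dividing by the Gaussian partition function}

By the model with $\beta=\infty$ we mean the \emph{spin model}. Here $V\equiv1$, $U_{xy}=\phi_x^*\phi_y$, and
\[
Z^\infty=\int\exp\Big(-\frac\alpha2\sum_{xy}|\phi_x-\phi_y|^2\Big)\prod_{x\in\La}{\rm d}\phi_x\,.
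\]
For this model we take $\sx_t=\phi|_{\Sigma_t}$ and $\Pi=1$ in Section~\ref{sec:transfer}. Define
\[
Z^{\sf G}=\prod_p\big(\alpha+\beta[p]^2\big)^{-(d-1)D/2},\qquad
Z^{{\sf G},\infty}=|G|\Big(\frac{\alpha|\La|}{2\pi}\Big)^{D/2}\prod_{p\ne0}[p]^{-D},
\]
and set $R=Z/Z^{\sf G}$ and $R^\infty=Z^\infty/Z^{{\sf G},\infty}$. For a momentum $\vec p$ of the slice, define $E(\vec p)\ge0$ by $4\sinh^2(E/2)=[\vec p]^2+\sm^2$. Carrying out the product over $p_0$ gives, for $\beta>0$,
\begin{equation}\label{eq:sinh}
Z^{\sf G}=c^{|\La|}\prod_{\vec p}\Big(2\sinh\frac{n_0E(\vec p)}2\Big)^{-(d-1)D},\qquad
Z^{{\sf G},\infty}=|G|\Big(\frac{\alpha|\Sigma|}{2\pi n_0}\Big)^{D/2}\prod_{\vec p\ne0}\Big(2\sinh\frac{n_0E(\vec p)}2\Big)^{-D},
\end{equation}
with $\sm=0$ in the second formula. Since $E(\vec p)\ge E(0)$ and $E(\vec p)\gtrsim|\vec p|$, it follows that
\begin{equation}\label{eq:gaussdefect}
\Delta_{Z^{\sf G}}(n)\lesssim\big(nE(0)\big)^{d-1}e^{-nE(0)}\qquad\text{if }nE(0)\ge1\,.
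\end{equation}
For $\beta=0$ this defect vanishes. The next claim starts the induction.

\begin{claim}\label{claim:laplace}
Fix $n$ and let $\alpha\to\infty$. Then $\Delta_{R^\infty}(n)\to0$, and $\Delta_R(n)\to0$ uniformly in $0\le\beta\le n^d\alpha^{3/2}$.
\end{claim}

\begin{proof}
This is Laplace's method on finitely many fixed tori. For $Z^\infty$, fix $\phi_0=1$ and use that the Laplacian pinned at one site has determinant $|\La|^{-1}\prod_{p\ne0}[p]^2$. This gives $R^\infty=(1+o(1))c^{|\La|}$.

Since $Z\ge\alpha^{-C}$, in the integral for $Z$ we may restrict to $U=e^A$ with $\|A\|\le\alpha^{-1/2}\log\alpha$. There $\sqrt{2\mathcal H}=(\alpha\|A\|^2+\beta\|\sd A\|^2)^{1/2}+o(1)$ uniformly, because $\sqrt{\alpha+\beta}\,\|A\|^2\to0$. The quadratic form has determinant $\alpha^{D|\La|}(Z^{\sf G})^{-2}$. A linear change of variables and dominated convergence give $R=(1+o(1))c^{|\La|}$.
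\end{proof}

The rest of the paper is mostly devoted to the following two propositions.

\begin{proposition}\label{prop:tracial}
Let $\eta>0$ and $K\ge1$. If $\alpha$ and the dyadic number $n$ are large enough in terms of $\eta$ and $K$, then $R^\infty$ is $\eta$-tracial at scale $n$. So is $R$, provided that
\begin{equation}\label{eq:regime}
\beta\alpha^{-3/2}\le n^d\qquad\text{and}\qquad\sm n\le K\,.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:match}
Let $\eta>0$. If $\alpha$ and the dyadic number $n$ are large enough in terms of $\eta$, and $\beta\alpha^{-3/2}\le n^d\le2^d\beta\alpha^{-3/2}$, then $\Delta_{R/R^\infty}(n)\le\eta$.
\end{proposition}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K$ be large, and put $\eps=e^{-2K}\le1/(2C_0)$ and $\eta=\eps/(4C_0)$. Choose a dyadic $n_*\ge K$ and $\alpha_0\ge1$ such that both propositions apply for $n\ge n_*$ and $\alpha\ge\alpha_0$. Increase $\alpha_0$ so that both defects in Claim~\ref{claim:laplace} are at most $\eps/2$ at scale $n_*$. By Lemma~\ref{lem:square} and induction, $\Delta_{R^\infty}(n)\le\eps/2$ for all dyadic $n\ge n_*$.

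Let $n_-$ and $n_+$ be the smallest dyadic numbers, not less than $n_*$, with $n_-^d\ge\beta\alpha^{-3/2}$ and $\sm n_+\ge K$. Then $n_-\le n_+$. We have $\Delta_R(n_-)\le\eps$: this follows from Claim~\ref{claim:laplace} if $n_-=n_*$, and from Proposition~\ref{prop:match} otherwise. Condition~\eqref{eq:regime} holds for $n_-\le n<n_+$, so Lemma~\ref{lem:square} and induction give $\Delta_R(n_+)\le\eps$. Therefore
\begin{equation}\label{eq:final}
\Delta_Z(n_+)\le e^{-2K}+\Delta_{Z^{\sf G}}(n_+)\,.
\end{equation}
Since $n_+E(0)\ge K/2$, the bound~\eqref{eq:gaussdefect} shows that Lemma~\ref{lem:criterion} applies with $\kappa=1$, once $K$ is a large constant. As $n_+\le\max\{n_*,2K/\sm\}$, this proves (2) and the existence of the limit.

The convergence is exponentially fast in the side length $\ell$, locally uniformly in $(\alpha,\beta)$. The derivatives of order $k$ of a torus expectation in $(\alpha,\beta)$ are $O(\ell^{dk})$. By interpolation between the $C^0$ and $C^k$ norms, all derivatives converge. This proves (1).

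Now let $\alpha\to\infty$ and $\sm\to0$, with $K$ fixed. Eventually $\sm n_+\in[K,2K]$, and $E(0)/\sm\to1$. By~\eqref{eq:gaussdefect} and~\eqref{eq:final}, we may take $\kappa=\sm n_+-C\log K$. Letting $K\to\infty$ gives the lower bound in (3).

For the upper bound we use Proposition~\ref{prop:CLT} below. Fix a unit vector $\tau\in\g$. Let $X_s$ be the sum of $\sqrt{\alpha\sm^d}\,\langle\tau,U_{x,x+e_1}\rangle$ over the sites with $\sm x\in se_0+[0,1)^d$. Apply Proposition~\ref{prop:CLT} on the torus of side $2n_+$, pass to infinite volume by Lemma~\ref{lem:criterion}, and let $K\to\infty$. We find that under $\mu_{\alpha,\beta}$ the pair $(X_0,X_s)$ converges to a centered Gaussian pair with variances $C(0)$ and covariance
\[
C(s)=\int_{\mathbb R^d}\frac{1+p_1^2}{1+|p|^2}\,e^{ip_0s}\prod_\mu\Big(\frac{\sin(p_\mu/2)}{p_\mu/2}\Big)^2\frac{{\rm d}p}{(2\pi)^d}\,.
\]
Integrating over $p_0$ by residues shows that $C(s)=e^{-(1+o(1))s}$ as $s\to\infty$. Since $\Cov(\sin X_0,\sin X_s)\to e^{-C(0)}\sinh C(s)$, the definition~\eqref{eq:gap} gives $\limsup\gap/\sm\le1$.
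\end{proof}

\section{Breakdown of the proof of Proposition~\ref{prop:tracial}}\label{sec:breakdown}

From now on we work along an \emph{admissible sequence}. This means that $\alpha\to\infty$, the dyadic scale $n\to\infty$, the ratios $n_\mu/n\in\{1,2,4\}$ are fixed, and either $\beta=\infty$ throughout or~\eqref{eq:regime} holds with $K$ fixed. The notation $o(\cdot)$ refers to this limit. Set
\[
\sa=(\alpha n^{d-2})^{-1/2},\qquad\sbb=(\beta n^{d-4})^{-1/2},\qquad\sh(r)=\big(r^{3-d/2}/\beta\big)^{1/2},\qquad\delta=\sa+\sh(n)\,.
\]
Here $\sa$ and $\sbb$ are the natural sizes, at scale $n$, of the fluctuations of the averaged Higgs field and of averaged Wilson loops. For $\beta<\infty$ we have $\sbb/\sa=\sm n\le K$, $\sh(n)^2/\sbb=n/\sqrt\beta\le K\alpha^{-1/2}$ and $\sa^2/\sbb\le\alpha^{-1/4}$. Hence
\begin{equation}\label{eq:scales}
n^2/\beta\to0\,,\qquad\sbb\lesssim\sa\,,\qquad\delta^2=o(\sa)\,,\qquad\text{and}\qquad\delta^2=o(\sbb)\ \text{ if }\beta<\infty\,.
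\end{equation}

\subsection{Control on the low modes}

Let $J_e=\Im U_e$. Let $F_p$ be the average of $\Im U_p$ over the four choices of the base corner. Put $\sW=(\sqrt\alpha J,\sqrt\beta F)$, and for a $\g$-valued 1-form $h$ put $\iota h=(\sqrt\alpha\,h,\sqrt\beta\,\sd h)$. When $\beta=\infty$, we drop the second components and allow only exact forms $h$. The \emph{Proca field} is the Gaussian 1-form $A$ with density proportional to $e^{-\|\iota A\|^2/2}$. Thus $\iota A$ is white noise projected onto the range of $\iota$.

A sequence of forms has \emph{low frequency} if its Fourier support lies in $\{|p|\le C/n\}$ for some fixed $C$. A bounded sequence is \emph{macroscopic} if, for each $\eps>0$, it is eventually within $\eps$ in $\ell^2$ of a low frequency sequence.

\begin{proposition}\label{prop:CLT}
For every macroscopic sequence $v$, we have $\bE e^{i\langle\sW,v\rangle}-\bE e^{i\langle\iota A,v\rangle}\to0$.
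\end{proposition}

When $\sm n$ is small, the spatially constant modes are widely spread but move slowly in time, and $J$ is too noisy to follow them. We measure them by Polyakov loops instead.

A \emph{random staircase} from $x$ is the following path. For $s=1,2,4,\dots$ in turn, and for each allowed direction in turn, toss a fair coin and either stay put or take $s$ steps in that direction. Let $\Psi(x)$ be the average of $U(\gamma)$ over the staircases which use all directions $\nu$, with all scales $s<n_\nu$. Let $\psi^\mu(x)$ be the same average with the direction $\mu$ forbidden. We call $\Psi$ and the $\psi^\mu$ \emph{frames}. They are covariant averages of the Higgs field over the torus and over a hyperplane. Let $P_\nu(x)=U([x,x+n_\nu e_\nu])$, and for $\nu\ne0$ put
\[
Y_\nu(t)=\frac1{n_\nu}\avg_{x\in\Sigma_t}\Im\big[\psi^0(x)^*P_\nu(x)\psi^0(x)\big]\,.
\]
We view $Y(t)$ as a constant 1-form on the slice. It depends only on the edges in $\Sigma_t$.

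\begin{lemma}\label{lem:zero}
The following hold with errors in $L^1$. If $\beta<\infty$, then for $t\le n_0$
\[
Y_\nu(t)-Y_\nu(0)=\sum_{u=0}^{t-1}\avg_{\Sigma_u}F_{0\nu}+o(\sbb/n)\,,\qquad\avg_tY_\nu(t)=\hat J_\nu(0)+o(\sa/n)\,.
\]
If $\beta=\infty$ and $\bar\phi_t=\avg_{\Sigma_t}\phi$, then for dyadic $t\le n_0$
\[
\bar\phi_0\wedge\bar\phi_t=\sum_{u=0}^{t-1}\avg_{\Sigma_u}J_0+o(\sa)\,,\qquad\hat J(0)=o(\sa/n)\,.
\]
\end{lemma}

The \emph{score} of a smooth vector field $X$ on configuration space is the function $\mathsf s$ such that $\bE[Xf]=\bE[\mathsf sf]$ for all smooth $f$.

\begin{lemma}\label{lem:shift}
Let $\beta<\infty$. There is a smooth function $\vartheta(U)\in[0,1]$, tending to $1$ in probability, with the following property. For each constant 1-form $h$ with $\|\iota h\|\lesssim1$, there is a vector field $X$ with score $\mathsf s$ such that, for all $v$, $t$ and $\nu\neq0$,
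\[
\|\mathsf s\|_2+\|X\vartheta\|_2\lesssim1\,,\qquad\|X\langle\sW,v\rangle\|_2\lesssim\|v\|\,,\qquad\big\|\vartheta\,(XY_\nu(t)-h_\nu)\big\|_2\lesssim\sbb/n\,.
\]
\end{lemma}

Lemma~\ref{lem:zero} is proved in Section~\ref{sec:linear}. Proposition~\ref{prop:CLT} and Lemma~\ref{lem:shift} are proved in Section~\ref{sec:CLT}.

\subsection{Combining the ingredients}

\begin{proof}[Proof of Proposition~\ref{prop:tracial}]
Arguing by contradiction, it suffices to construct the required operator along a subsequence of any admissible sequence. We fix the direction $0$ and the ratios $n_\nu/n$ for $\nu\ne0$. We compare the three tori with $n_0=kn/2$, $k\in\{2,4,8\}$. Each is cut into $k$ slabs of thickness $n/2$, centered at the times $t_j=jn/2$, $1\le j\le k$. Assume first that $\beta<\infty$. We may assume that $\theta=\sm n$ converges, possibly to $0$.

\smallskip\noindent\emph{Step 1: oscillators.} Choose a real orthonormal basis $(u_a)$ of $\g$-valued 1-forms on the slice, such that $u_a$ has momenta $\pm\vec p_a$ and is exact, co-exact or constant. Put $\omega_a^2=[\vec p_a]^2+\sm^2$. In the three cases, respectively, define
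\[
q_a(t)=\sqrt{\frac\alpha n}\,\frac{\langle J|_{\Sigma_t},u_a\rangle}{\omega_a}\,,\qquad
q_a(t)=\sqrt{\frac\beta n}\,\frac{\langle F|_{\Sigma_t},\sd u_a\rangle}{[\vec p_a]^2}\,,\qquad
q_a(t)=\sqrt{\frac\beta n}\,\langle Y(t),u_a\rangle\,.
\]
Suppose for a moment that $(J,F,Y)$ is replaced by $(A,\sd A,A)$. The Proca covariance is $\beta^{-1}(1+\sm^{-2}\sd\sd^*)([p]^2+\sm^2)^{-1}$. So the $q_a$ become independent Gaussian processes with spectral densities $n^{-1}([p_0]^2+\omega_a^2)^{-1}$. In the time $t/n$, these approximate periodic Ornstein--Uhlenbeck processes with period $k/2$ and frequencies $\Omega_a=\lim n\omega_a$. By Mehler's formula, the values of such a process at the $k$ times $j/2$ have joint density
\begin{equation}\label{eq:mehler}
2\sinh(k\Omega/4)\,\mathcal M_\Omega(b)^k\,,\qquad\mathcal M_\Omega(b)=\Big(\frac{\Omega}{2\pi\sinh(\Omega/2)}\Big)^{1/2}e^{-\Omega b^2\tanh(\Omega/4)}\,,
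\end{equation}
at the point $(b,\dots,b)$. For the $D'=(d-1)D$ constant modes we use instead the variables
\begin{equation}\label{eq:zerovars}
\theta q_a(t_1)\,,\qquad q_a(t_j)-q_a(t_1)\quad(2\le j\le k)\,.
\end{equation}
Their Gaussian limit is non-degenerate even if $\theta\to0$. Its density at $(y,0,\dots,0)$ is the positive number
\begin{equation}\label{eq:mehler0}
\lim\ \theta^{-1}\,2\sinh(k\theta/4)\,\mathcal M_\theta(y/\theta)^k\,.
\end{equation}

\smallskip\noindent\emph{Step 2: pinning.} Let $\mathcal A$ be the set of non-constant modes with $n|\vec p_a|\le C_\eta$. We choose $C_\eta$ so large that the remaining non-constant modes contribute $c^ke^{\pm\eta/3}$ to the product~\eqref{eq:sinh}. For small $\eps>0$, let $\bar q_{a,j}$ be the average of $q_a(t)$ over $|t-t_j|\le\eps n$, and let $\varphi$ be the centered Gaussian density with variance $\eps$. For $y\in\mathbb R^{D'}$ set
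\[
w(y)=\prod_{j=1}^k\Big(\prod_{a\in\mathcal A}\varphi(\bar q_{a,j})\prod_{a\text{ constant}}\varphi\big(q_a(t_j)-y_a/\theta\big)\Big)\,,\qquad g_k(y)=\theta^{-D'}\,\bE\,w(y)\,.
\]
The $j$-th factor depends only on the $j$-th slab, and is invariant under the reflection of that slab. Inserting it into the transfer operator of the slab gives a self-adjoint Hilbert--Schmidt operator $M_y$, which does not depend on $k$. Therefore
\begin{equation}\label{eq:traceM}
\tr M_y^k=Z\,\theta^{D'}g_k(y)\,.
\end{equation}

\smallskip\noindent\emph{Step 3: a local limit theorem.} By Lemma~\ref{lem:zero}, each of the variables $\bar q_{a,j}$ and~\eqref{eq:zerovars} equals $\langle\sW,v\rangle+o(1)$ for a macroscopic $v$. For the Proca field, the same variable equals $\langle\iota A,v\rangle$. So by Proposition~\ref{prop:CLT} these variables have the same joint limit as for the Proca field.

The integral of $g_k$ against a bounded continuous function is the expectation of a bounded continuous function of these variables and of $\theta$; to see this, substitute $y=\theta q(t_1)+\theta b$. Hence $g_k$ converges weakly to a continuous function $g_k^\eps$, given by a Gaussian integral. As $\eps\to0$, the function $g_k^\eps$ converges locally uniformly to the product of the densities~\eqref{eq:mehler} at $b=0$, over $a\in\mathcal A$, and the densities~\eqref{eq:mehler0}.

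We claim that $g_k\to g_k^\eps$ in $L^1_{\rm loc}$. Let $\nabla w$ be the gradient of $w$ in the variables $\bar q_{a,j}$ and $q_a(t_j)$. For every configuration,
\[
\theta^{-D'}\int\big(w+|\nabla w|\big)\,{\rm d}y\le C_\eps\,.
\]
So $\tilde g_k=\theta^{-D'}\bE[\vartheta w]$ differs from $g_k$ by $o(1)$ in $L^1$. For a constant mode $a$, apply Lemma~\ref{lem:shift} with $h=u_a/\sqrt{\alpha n}$ on every slice. Then $Xq_a(t_j)=1/\theta$, and $X$ annihilates the other variables, up to errors which are bounded in $L^2$ after multiplication by $\vartheta$. Thus $\vartheta\,|\partial_{y_a}w+Xw|\le\mathcal R\,|\nabla w|$, where $\mathcal R$ does not depend on $y$ and $\|\mathcal R\|_2\le C_\eps$. Also $\bE[\vartheta Xw]=\bE[(\mathsf s\vartheta-X\vartheta)w]$. It follows that $\int|\partial_{y_a}\tilde g_k|\,{\rm d}y\le C_\eps$, and Rellich's theorem proves the claim.

Along a subsequence there is therefore a point $y$ in the unit ball with $g_k(y)\to g_k^\eps(y)$ for $k=2,4,8$. The hyperbolic sines in~\eqref{eq:mehler} and~\eqref{eq:mehler0} cancel those in~\eqref{eq:sinh}. Hence, if $\eps$ is small, eventually
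\[
\big|\log\big(Z^{\sf G}\,\theta^{D'}g_k(y)\big)-k\log c\big|\le\eta\,,
\]
with $c$ independent of $k$. By~\eqref{eq:traceM}, the operator $M=(M_y/c)^2$ is as required.

\smallskip\noindent\emph{Step 4: the spin model.} For $\beta=\infty$ we keep only the exact modes, with $\sm=0$. Let $L=(\alpha|\Sigma|/n)^{1/2}\asymp1/\sa$. We replace the factor for the constant modes in the $j$-th slab by
\[
\mathbf 1\{|\bar\phi_{t_j}-1|\le c_1\}\ \varphi^{\otimes D}\big(L\,\Im\bar\phi_{t_j}\big)\,,
\]
where $c_1$ is a small constant. The measure is invariant under $\phi\mapsto g\phi$, so we may average the weight $w$ over $g\in G$. On the set $\{g:|g\bar\phi_{t_1}-1|\le c_1\}$, the map $g\mapsto b=L\,\Im(g\bar\phi_{t_1})$ is injective with Jacobian of order $L^D$. Thus $L^D\int w(g\phi)\,{\rm d}g\le C_\eps$.

By Lemma~\ref{lem:frames} below, $\bar\phi_{t_1}$ is within $o(1)$ of $G$ and $\bar\phi_{t_j}-\bar\phi_{t_1}=O(\sa)$, both in probability. For bounded $b$ we then have $g=\bar\phi_{t_j}^*+o(1)$ and ${\rm d}g=(1+o(1))|G|^{-1}L^{-D}{\rm d}b$. By Lemma~\ref{lem:zero},
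\[
L\,\Im(g\bar\phi_{t_j})=b+L\sum_{i<j}\bar\phi_{t_i}\wedge\bar\phi_{t_{i+1}}+o(1)=b+L\sum_{t_1\le u<t_j}\avg_{\Sigma_u}J_0+o(1)\,.
\]
By Proposition~\ref{prop:CLT}, the last sums converge to the values of a Brownian bridge in $\g$ of duration $k/2$, independent of the oscillators. These values have joint density $(\pi k)^{D/2}\pi^{-kD/2}$ at the origin. So, as $\eps\to0$, the constant mode contributes the factor $c^k|G|^{-1}(2\pi n_0/(\alpha|\Sigma|))^{D/2}$ to $\bE w$. This cancels the prefactor of $Z^{{\sf G},\infty}$ in~\eqref{eq:sinh}, and we conclude as before.
\end{proof}

\section{Gaussian domination for odd observables}\label{sec:GD}

We use the notation of Section~\ref{sec:transfer}. Let $O(\sx,\sy)$ be a real polynomial in the real coordinates of two slices. It is \emph{odd} if $O(\sy,\sx)=-O(\sx,\sy)$. Write $O_t=O(\sx_t,\sx_{t+1})$. Let $\zeta$ be an independent standard \emph{complex} Gaussian vector in the complexified slice space. Thus each real coordinate of a matrix $V_e$ or $\phi_x$ receives a noise of variance $1/\beta$ or $1/\alpha$, respectively. Extend $O$ holomorphically and set
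\[
\Ga(O)=\big(\bE\,|O(\sx_0+\zeta,\sx_1)-O(\sx_0,\sx_1)|^2\big)^{1/2}\,.
\]
Matrix valued polynomials are treated one real coordinate at a time.

\begin{lemma}\label{lem:GD}
\begin{enumerate}
\item[{\rm(a)}] Let $f(\sx_0,\dots,\sx_s)$ be bounded and change sign when its arguments are reversed. Then its translates to slabs in $[0,n_0]$ with disjoint interiors have non-positive correlations.
\item[{\rm(b)}] If $O$ is odd and $t\le n_0$, then $\|O_0+\dots+O_{t-1}\|_2\le\sqrt t\,\Ga(O)$.
\item[{\rm(c)}] If $O$ is odd and gauge invariant, then $\|\sum_{t=0}^{n_0-1}c_tO_t\|_2\le\|c\|\,\Ga(O)$ for all real $(c_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the transfer operator of the slab with $f$ inserted. Then $B^*=-B$. The correlation in (a) is $-Z^{-1}\tr(B^*T^iB\cdot T^j\Pi)$ for some $i,j\ge0$, and this is non-positive.

Now let $B$ have kernel $T(\sx,\sy)O(\sx,\sy)$. Define two operators with values in $L^2(\zeta)$ by
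\[
(\mathcal Uu)(\zeta)=\int e^{\langle\zeta,\sy\rangle}v(\sy)u(\sy)\,{\rm d}\sy\,,\qquad
(\mathcal Vu)(\zeta)=\int e^{\langle\zeta,\sy\rangle}O(\zeta,\sy)v(\sy)u(\sy)\,{\rm d}\sy\,,
\]
where the pairing is extended bilinearly. For polynomials $f,g$ we have the Gaussian shift formula
\[
\bE_\zeta\big[e^{\langle\bar\zeta,\sx\rangle+\langle\zeta,\sy\rangle}f(\bar\zeta)g(\zeta)\big]=e^{\langle\sx,\sy\rangle}\,\bE_\zeta\big[f(\sy+\bar\zeta)g(\sx+\zeta)\big]\,,
\]
and $\bE_\zeta\,g(\sx+\zeta)=g(\sx)$. Hence $\mathcal U^*\mathcal U=T$ and $\mathcal U^*\mathcal V=B$. Also, by oddness,
\begin{equation}\label{eq:bargmann}
0\le Z^{-1}\tr\big(\mathcal V^*\mathcal V\,T^{n_0-1}\Pi\big)=-\bE\big[O(\sx_0,\sx_1+\bar\zeta)\,O(\sx_0+\zeta,\sx_1)\big]\le\Ga(O)^2-\bE O_0^2\,.
\end{equation}
In the last step we subtracted from both factors their mean in $\zeta$, and used Cauchy--Schwarz and the symmetry of the law of $(\sx_0,\sx_1)$. Together with (a), this proves (b).

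In (c), $B$ commutes with $\Pi$. Let $u_i$ be real orthonormal eigenfunctions of $\Pi T$, with eigenvalues $\lambda_i>0$; they span the range of $\Pi$, since $T$ is injective. Put
\[
\mathcal G(t)=Z^{-1}\sum_{i,j}\langle u_i,Bu_j\rangle^2\,\lambda_i^{t-1}\lambda_j^{n_0-t-1}\,,\qquad0\le t\le n_0\,.
\]
Then $\bE[O_0O_t]=-\mathcal G(t)$ for $0<t<n_0$. The vectors $\mathcal Uu_i/\sqrt{\lambda_i}$ are orthonormal, so $\sum_i\langle u_i,Bu_j\rangle^2/\lambda_i\le\|\mathcal Vu_j\|^2$ by Bessel's inequality. Thus~\eqref{eq:bargmann} gives $\bE O_0^2\le\Ga(O)^2-\mathcal G(0)$. Symmetrizing in $i$ and $j$, we see that $\mathcal G$ is a positive combination of functions $\cosh(E(t-n_0/2))$. These are positive definite on $\bZ/n_0\bZ$, and (c) follows.
\end{proof}

A \emph{word} is a product of $O(n)$ matrices $V_e,\phi_x$ from $\sx$ and $\sy$, or their adjoints, in which each variable occurs $O(1)$ times and at most two factors are Higgs variables. Consider a linear combination $O=\sum_w\nu(w)\,w$ of words, or its image under $\Im$. For each variable of $\sx$, let $\rho(e)$ or $\rho(x)$ be the total $|\nu|$-mass of the words that contain it. The \emph{energy} of $O$ is
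\[
\mathcal E=\mathcal E_V+\mathcal E_\phi\,,\qquad\mathcal E_V=\frac1\beta\sum_e\rho(e)^2\,,\qquad\mathcal E_\phi=\frac1\alpha\sum_x\rho(x)^2\,.
\]

\begin{lemma}\label{lem:words}
Uniformly over configurations, $O(\sx+\zeta,\sy)-O(\sx,\sy)$ has norm $O(\sqrt{\mathcal E})$ in $L^6(\zeta)$. Among its terms of degree at least two in $\zeta$, those involving the noise of some edge have total variance $o(\mathcal E_V)$, and the others have total variance $o(\mathcal E_\phi)$. If $O$ is odd, then $\Ga(O)+\|O_0\|_6\lesssim\sqrt{\mathcal E}$.
\end{lemma}

\begin{proof}
For two words, let $\kappa=\kappa_V+\kappa_\phi$ be the sum of the noise variances, $1/\beta$ or $1/\alpha$, over their common variables in $\sx$. Then $\kappa\lesssim n/\beta+1/\alpha=o(1)$. Distinct monomials in $\zeta$ are orthogonal. So the parts of degree $k$ of the two words have covariance at most $(C\kappa)^k$. The bound is $C^k\kappa_V\kappa^{k-1}$ for the monomials involving an edge, and $(C\kappa_\phi)^k$ for the others. Summing $\kappa_V$ and $\kappa_\phi$ against $|\nu|\otimes|\nu|$ gives $\mathcal E_V$ and $\mathcal E_\phi$. This proves the $L^2$ bounds. The $L^6$ bound follows from hypercontractivity, which costs a factor $5^{k/2}$ in degree $k$.

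Finally, apply Lemma~\ref{lem:GD}(b) to the cube of a coordinate of $O$, which is again odd. For that coordinate we get $\bE O_0^6\lesssim\mathcal E\,\bE O_0^4+\mathcal E^2\,\bE O_0^2+\mathcal E^3$, and hence $\bE O_0^6\lesssim\mathcal E^3$.
\end{proof}

In particular, if $f$ is a combination of words in one slice, with energy $\mathcal E$, then
\begin{equation}\label{eq:increment}
\|f(\sx_t)-f(\sx_0)\|_2\lesssim\sqrt{|t|\,\mathcal E}\quad\text{for }|t|\lesssim n\,,\qquad\|f(\sx_1)-f(\sx_0)\|_6\lesssim\sqrt{\mathcal E}\,.
\end{equation}

\section{Estimates on Wilson lines}\label{sec:lines}

A path in $\bZ^d$ is \emph{$r$-tame} if it is a concatenation of boundedly many pieces. Each piece is a straight segment or a part of a staircase, has length $O(r)$, and may be traversed in either direction. We always have $r\lesssim n$, and \emph{tame} means $n$-tame.

Consider a random staircase in $k$ directions. Its moves of length $s$ use $O(s^k)$ edges, each with probability $O(s^{1-k})$. Summing the $\ell^2$ norms over the scales $s\le r$ gives
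\begin{equation}\label{eq:flow}
\sum_e\mathbb P(e\in\gamma)^2\lesssim\Big(\sum_{s\le r\text{ dyadic}}s^{1-k/2}\Big)^2\,.
\end{equation}
For $k=d$ this is $O(1)$. For $k=d-1$ it is $O(\se(r))$, where $\se(r)=1$ if $d=4$ and $\se(r)=\log^2(2r)$ if $d=3$.

Given $x,y$ in a slice and a dyadic $s$, the \emph{spread path} of width $s$ is the following random path in the slice. It follows a staircase with scales below $s$ from $x$ to a point $x+u$. It then goes to $y+u$, one coordinate at a time, and descends the translated staircase to $y$. For this path,
\begin{equation}\label{eq:spread}
\sum_e\mathbb P(e\in\gamma)^2\lesssim\se(s)+|x-y|\,s^{2-d}\,.
\end{equation}

\begin{lemma}\label{lem:loops}
If $\gamma$ is an $r$-tame closed loop in $\bZ^d$, then $\|U(\gamma)-1\|_2\lesssim\sh(r)$. If $\gamma$ is a $1\times r$ rectangle, then $\|U(\gamma)-1\|_6\lesssim\sqrt{r/\beta}$.
\end{lemma}

\begin{proof}
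Let $H(k,t)$ be the largest value of $\|U(\gamma)-1\|_2$ over rectangles with sides at most $k$ and $t$. Apply~\eqref{eq:increment} to the product of $V$ along a segment. This gives the second assertion, and also $H(k,t)\lesssim\sqrt{kt/\beta}$.

The function $|U-1|$ is conjugation invariant and subadditive. By straightening the staircases one scale at a time, we can write an $r$-tame loop as a product of conjugates of rectangles, with $O(1)$ rectangles of sides $O(s)$ for each dyadic $s\lesssim r$. So $r$-tame loops have $\|U(\gamma)-1\|_2\lesssim r/\sqrt\beta$. For the same reason, it suffices to show that $H(r,r)\lesssim\sh(r)$.

Replacing a segment of length at most $k$ by a spread path of width $s$ changes its holonomy by $O(H(s,k)+s/\sqrt\beta)$ in $L^2$. Apply~\eqref{eq:increment} to the average over spread paths. By~\eqref{eq:spread},
\[
H(k,t)\lesssim\sqrt{t\,\big(\se(s)+ks^{2-d}\big)/\beta}+H(s,k)+s/\sqrt\beta\,.
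\]
Take $s\asymp\sqrt r$. The choice $(k,t)=(s,r)$ gives $H(s,r)\lesssim\sqrt{r\se(r)/\beta}\lesssim\sh(r)$. The choice $(k,t)=(r,r)$ then gives $H(r,r)\lesssim\sh(r)$.
\end{proof}

We need one more average. Fix a dyadic $r\asymp n$, and let $I=\{2,\dots,d-1\}$. Let $\chi(x)$ be the average of $U(\gamma)$ over the paths that go, one coordinate at a time, from $x$ to a uniform point of $x+[0,r)^I$.

\begin{lemma}\label{lem:frames}
Let $\psi,\psi'$ be frames and let $\gamma$ be a tame path from $x$ to $y$. Uniformly in $\gamma$:
\begin{enumerate}
\item[{\rm(a)}] $\|U(\gamma)-1\|_2=o(1)$, and so $\|\psi(x)-1\|_2=o(1)$.
\item[{\rm(b)}] $\|U(\gamma)\psi'(y)-\psi(x)\|_2\lesssim\delta$. In particular, $\|(P_\nu(x)-1)\psi(x)\|_2\lesssim\delta$.
\item[{\rm(c)}] $\|\chi(x)-\psi(x)\|_2^2=o(\sa)$.
\item[{\rm(d)}] If $x,y$ are neighbors, then $\|U_{xy}\Psi(y)-\Psi(x)\|_2^2\lesssim1/\beta+1/(\alpha|\La|)$.
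\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa$ be a probability measure on the sites within distance $O(s)$ of $x$. Let $\psi_\kappa$ be the average of $U(\gamma)$ over $s$-tame paths from $x$ whose endpoint has law $\kappa$. By Lemma~\ref{lem:loops}, the choice of paths affects $\psi_\kappa$ only by $O(\sh(s))$ in $L^2$.

Suppose that $\kappa$ lives on a hyperplane normal to $e_\mu$, and let $\kappa'$ be its translate by $te_\mu$, with $|t|\lesssim s$. Move the base point into the hyperplane and use spread paths of width $s$. By~\eqref{eq:spread} and convexity, the energy is $O(\|\kappa\|^2/\alpha+\se(s)/\beta)$. So~\eqref{eq:increment} gives
\begin{equation}\label{eq:translate}
\|\psi_{\kappa'}-\psi_\kappa\|_2\lesssim\sqrt{|t|/\alpha}\,\|\kappa\|+\sh(s)\,.
\end{equation}
Consequently, each of the following operations on a uniform measure costs $O((\alpha s^{d-2})^{-1/2}+\sh(s))$: thickening a $(d-1)$-dimensional cube of side $s$ to a $d$-dimensional one, translating the latter by $O(s)$, and doubling its side. Taking $s\asymp n$ proves (b). Summing over dyadic $s\le n$, starting from the point masses at $x$ and $y$, gives $\|U(\gamma)-1\|_2\lesssim\alpha^{-1/2}+\delta$. This is (a).

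For (c), start from the uniform measure on $[0,r)^I$. Thicken it to width $\lceil\sqrt n\rceil$ in direction $0$, and then to width $r$ in direction $1$. By~\eqref{eq:translate}, the squared cost of each step is $O(n^{5/2-d}/\alpha+\delta^2)$, which is $o(\sa)$. The result is a mixture of $(d-1)$-dimensional cubes of side $r$, so it is within $O(\delta)$ of $\psi(x)$.

For (d), let $\mathsf t_\mu f(x)=U_{x,x+e_\mu}f(x+e_\mu)$. Then $\Psi$ is the product of the operators $\frac12(1+\mathsf t_\nu^s)$, with the smallest scales on the left, applied to the constant function $1$. We move the factor $\mathsf t_\mu-1$ through this product from left to right, using
\[
\frac{\mathsf t_\mu^s-1}s\cdot\frac{1+\mathsf t_\mu^s}2=\frac{\mathsf t_\mu^{2s}-1}{2s}\,.
\]
At scale $s$, commuting past the factors with $\nu\ne\mu$ costs $O(\sh(s)/s)$, by Lemma~\ref{lem:loops}. These costs sum to $O(\beta^{-1/2})$. At the end the factor has become $(P_\mu-1)/n_\mu$. Moving it back to the far left costs $O(\sh(n)/n)$ and leaves $(P_\mu-1)\psi^\mu/n_\mu$. By (b) this is $O(\delta/n)$, and (d) follows.
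\end{proof}

Fix $x\in\Sigma_0$ and let $\psi_t=\phi_{x+te_0}\psi^0(x+te_0)$. This is an average of words in $\sx_t$. The next lemma says that a long Wilson line between frames is nearly the sum of its steps.

\begin{lemma}\label{lem:area}
For dyadic $t\le n_0$, we have $\big\|\psi_0\wedge\psi_t-\sum_{u=0}^{t-1}\psi_u\wedge\psi_{u+1}\big\|_1=o(\sa)$.
\end{lemma}

\begin{proof}
With $b_\pm=\psi_{\pm s}-\psi_0$, we have
\[
\psi_{-s}\wedge\psi_0+\psi_0\wedge\psi_s-\psi_{-s}\wedge\psi_s=b_+\wedge b_-\,.
\]
Up to sign, the quantity to be bounded is therefore a sum over dyadic $s<t$ of $t/(2s)$ consecutive translates of $b_+\wedge b_-$. By~\eqref{eq:increment} and $1/\beta\lesssim1/(\alpha n^2)$, we have $\|b_\pm\|_2^2\lesssim s\,\se(n)/(\alpha n^2)$. For $d=3$ the total is thus $O(\sa^2\log^3n)=o(\sa)$.

Let $d=4$, so that $\|b_\pm\|_2\lesssim\sqrt s\,\sa$ and $1/\beta\lesssim\sa^2$. The same bound now loses a factor $\log n$, which we must remove. Fix $s$ and a dyadic $w\asymp(n/s)^{1/5}$. Split the staircase at scale $w$, and write $\psi_u=K_u\psi_u^>$. Here $K_u$ averages the parallel transport in $\Sigma_u$ over the scales below $w$, and $\psi_u^>(\cdot)$ is built from the remaining scales. Decompose
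\[
b_\pm=b_\pm'+b_\pm''\,,\qquad b_\pm'=(K_{\pm s}-K_0)\psi_{\pm s}^>\,,\qquad b_\pm''=K_0(\psi_{\pm s}^>-\psi_0^>)\,.
\]
We claim that
\begin{equation}\label{eq:split}
\|b_\pm'\|_4\lesssim w\sqrt s\,\sa\,,\qquad\|b_\pm''\|_2\lesssim w^{-1/2}\sqrt s\,\sa\,.
\end{equation}
Each path in $K$ has $O(w)$ edges. By the second part of Lemma~\ref{lem:loops}, its holonomy changes by $O(w\sqrt s\,\sa)$ in $L^4$ over any time up to $s$. This gives the first bound.

For the second, let $\bar K_u=\frac12(K_u+K_{u+1})$, and consider the odd polynomial $O_u=\bar K_u(\psi_{u+1}^>-\psi_u^>)$. Counting edges as in~\eqref{eq:flow} gives three energy bounds:
\begin{itemize}
\item a single path of $K$ has energy $O(w\sa^2)$;
\item $\psi^>$ at a fixed base point has energy $O(w/\beta+w^3/(\alpha n^3))=O(w\sa^2)$;
\item $K\psi^>$, with the matrices in $K$ held fixed, has energy $O(1/(w\beta)+1/(\alpha n^3))=O(\sa^2/w)$.
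\end{itemize}
The change of $O$ under the noise is the sum of two terms: $\bar K$ times the change of $\psi^>$, and the change of $\bar K$ times $\psi^>(\sx_1)-\psi^>(\sx_0+\zeta)$. By Lemma~\ref{lem:words} and H\"older's inequality, $\Ga(O)\lesssim\sa w^{-1/2}+w\sa^2\lesssim\sa w^{-1/2}$. Moreover,
\[
\Big\|b_+''-\sum_{u<s}O_u\Big\|_2\le\sum_{u<s}\big\|(K_0-\bar K_u)(\psi_{u+1}^>-\psi_u^>)\big\|_2\lesssim s\cdot w\sqrt s\,\sa\cdot\sqrt w\,\sa\,.
\]
Since $w^2s\,\sa\lesssim1$, Lemma~\ref{lem:GD}(b) now gives the second bound in~\eqref{eq:split}.

The function $b_+'\wedge b_-'$ is odd under the reflection of $[-s,s]$, so Lemma~\ref{lem:GD}(a) applies to its translates. Using the triangle inequality for the other terms, we find that the scale $s$ contributes at most a constant times
\[
\sqrt{n/s}\;w^2s\,\sa^2+(n/s)\,w^{-1/2}s\,\sa^2\lesssim n\sa^2(s/n)^{1/10}\,.
\]
The sum over $s$ is $O(n\sa^2)=O(\sa/\sqrt\alpha)$.
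\end{proof}

\section{The linearized field equations}\label{sec:linear}

\subsection{Replacing Wilson lines by their currents}

Let $O=\sum_\gamma\nu(\gamma)\Im U(\gamma)$ be an odd combination of tame paths in the slab between $\Sigma_0$ and $\Sigma_1$. We represent $U(\gamma)$ by the word $\phi_x^*V(\gamma)\phi_y$. The \emph{current} of $O$ is the 1-chain $j=\sum\nu(\gamma)\gamma$. By oddness, it can be written uniquely as $j=k+\partial\sigma$, where $k$ is a chain of vertical edges, $\sigma$ is a chain of vertical plaquettes, and $\partial$ is the boundary operator. Put
\[
O^{\rm lin}=J(k)+F(\sigma)\,.
\]
Write $\Ga^2=\Ga_V^2+\Ga_\phi^2$, where $\Ga_V$ comes from the monomials in $\zeta$ that involve some edge. Both $\Ga_V$ and $\Ga_\phi$ are seminorms.

In the gauge where $\phi=1$ on $\Sigma_0$, every subword is $1+o(1)$ in $L^2$, by Lemma~\ref{lem:frames}(a). So the derivative of $O$ with respect to $V_e$ is $j(e)\Im+o(\rho(e))$, and its derivative with respect to $\phi_x$ is $\partial j(x)\Im+o(\rho(x))$. Lemma~\ref{lem:words} bounds the terms of higher degree. Thus, for each unit vector $\tau\in\g$,
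\begin{equation}\label{eq:sharp}
\Ga_V(\langle\tau,O\rangle)\le\beta^{-1/2}\big\|j|_{\Sigma_0}\big\|+o\big(\sqrt{\mathcal E_V}\big)\,,\qquad
\Ga_\phi(\langle\tau,O\rangle)\le\alpha^{-1/2}\big\|\partial j|_{\Sigma_0}\big\|+o\big(\sqrt{\mathcal E_\phi}\big)\,.
\end{equation}
For plaquettes there is a better bound on $\Ga_\phi$. We have $\Im(\phi^*V_p\phi)=\Im(\phi^*(V_p-1)\phi)$ as polynomials, and $\|V_p-1\|_2\lesssim\beta^{-1/2}$. Therefore
\begin{equation}\label{eq:plaq}
\Ga_\phi(F(\sigma))\lesssim(\alpha\beta)^{-1/2}\|\sigma\|\,.
\end{equation}

\begin{lemma}\label{lem:IR}
We have $\|\langle\sW,v\rangle\|_2\lesssim\|v\|$ for all $v$. Suppose that $v$ is supported on vertical edges and plaquettes, and is the product of a vector $\tau\in\g$, a real function of $x_0$, and a real form independent of $x_0$. Then $\|\langle\sW,v\rangle\|_2\le(1+o(1))\|v\|$.
\end{lemma}

\begin{proof}
The second assertion follows from~\eqref{eq:sharp},~\eqref{eq:plaq} and Lemma~\ref{lem:GD}(c). It bounds each real Fourier mode of each component of $\sW$, since every component is vertical for some direction. The first assertion follows by translation invariance.
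\end{proof}

\begin{lemma}\label{lem:lin}
Suppose that $\nu$ has bounded total variation, and let $O(x)$ be the translate of $O$ by $x$. Let $u(x)$ be the product of a bounded function of $x_0$ and a bounded function of the other coordinates. Then
\[
\big\|\avg_{x\in\La}u(x)\big(O(x)-O^{\rm lin}(x)\big)\big\|_2=o(\sa/n)\,.
\]
If $\beta<\infty$ and $O=\partial_0\Im[\psi^{0*}U(\gamma)\psi^0]$, where $\gamma$ is a square or a Polyakov loop in the slice, then the error is $o(\sbb/n)$.
\end{lemma}

\begin{proof}
Replace $O$, $k$ and $\sigma$ by their weighted averages over the slice. Then $\rho(e)\lesssim n/|\Sigma|$ and $|\sigma|\lesssim n/|\Sigma|$, while $O$ and $J(k)$ have $\rho(x)\lesssim1/|\Sigma|$. The corresponding energies are $O(\sbb^2/n)$ and $O(\sa^2/n)$. The current of $O-O^{\rm lin}$ vanishes, and the current of $O-J(k)$ has no boundary. So~\eqref{eq:sharp} and~\eqref{eq:plaq} give
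\[
\Ga_V(O-O^{\rm lin})+\Ga_\phi(F(\sigma))=o(\sbb/\sqrt n)\,,\qquad\Ga_\phi(O-J(k))=o(\sa/\sqrt n)\,.
\]
The first assertion now follows from Lemma~\ref{lem:GD}(c).

In the second case $k=0$. We may replace $V(\gamma)$ by $V(\gamma)-1$, since $\Im(\psi^*\psi)=0$ identically. The Higgs noise changes the frame by $O(\sa/\sqrt n)$ in $L^4(\zeta)$. Also $\|(U(\gamma)^{\pm1}-1)\psi^0\|_2\lesssim\delta$, by Lemma~\ref{lem:frames}(b). Hence $\Ga_\phi(O)\lesssim\delta\sa/\sqrt n+\sa^2/n$, which is $o(\sbb/\sqrt n)$ by~\eqref{eq:scales}.
\end{proof}

\subsection{The Bianchi identity and the curl of the current}

\begin{proposition}\label{prop:maxwell}
Let $|p|\lesssim1/n$. Then, in $L^1$,
\[
\widehat{\sd J}(p)-\hat F(p)=o(\sa/n^2)\,.
\]
If $\beta<\infty$, then also $\widehat{\sd F}(p)=o(\sbb/n^3)$ and $\hat F(0)=o(\sbb/n^2)$. If $\beta=\infty$, then $F=0$.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:zero} and Proposition~\ref{prop:maxwell}]
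\emph{Constant modes.} The formula for $Y_\nu(t)-Y_\nu(0)$ is Lemma~\ref{lem:lin} for a Polyakov loop. Taking $t=n_0$ gives $\hat F(0)=o(\sbb/n^2)$.

Next, apply Lemma~\ref{lem:area} in the direction $\nu$, with $t=n_\nu$, and apply Lemma~\ref{lem:lin} to the single steps $\psi_u\wedge\psi_{u+1}$. For one step, $k$ has total mass $1$ and $\sigma$ has total variation $O(n)$. So
\[
n_\nu^{-1}\avg_\La\Im\big[\psi^{\nu*}P_\nu\psi^\nu\big]=\hat J_\nu(0)+O\big(n|\hat F(0)|\big)+o(\sa/n)=\hat J_\nu(0)+o(\sa/n)\,.
\]
On the left we may replace $P_\nu$ by $P_\nu-1$. By Lemma~\ref{lem:frames}(b), replacing $\psi^\nu$ by $\psi^0$ then costs $O(\delta^2/n)$. This gives the formula for $\avg_tY_\nu$. If $\beta=\infty$, then $P_\nu=1$ and $\psi_t=\bar\phi_t$, and the same two lemmas give the remaining assertions of Lemma~\ref{lem:zero}.

\smallskip\noindent\emph{The Bianchi identity.} Choose a dyadic $r\asymp n$ with $r|p|\le1$. Let $S_\mu f(x)=\sum_{u=0}^{r-1}f(x+ue_\mu)$. The Fourier multiplier of $S_\mu$ at $p$ has modulus of order $n$. Take any three directions, say $0,1,2$. Let $\Theta_0(x)=\Im[\psi^0(x)^*U(\gamma)\psi^0(x)]$, where $\gamma$ is the $r\times r$ square at $x$ in the $(1,2)$-plane. Define $\Theta_1$ and $\Theta_2$ cyclically.

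The six faces of a cube of side $r$, suitably oriented and joined to the corner $x$, have holonomies whose product is $1$. Each is $1+O(\delta)$ in $L^2$. So the sum of their differences from $1$ is $O(\delta^2)$ in $L^1$. Place this sum between $\Psi(x)^*$ and $\Psi(x)$, and change frames by Lemma~\ref{lem:frames}(b). This gives
\[
S_0\partial_0\Theta_0+S_1\partial_1\Theta_1+S_2\partial_2\Theta_2=O(\delta^2)=o(\sbb)\qquad\text{in }L^1\,.
\]
We have $(\partial_0\Theta_0)^{\rm lin}=-S_1S_2(\partial_1F_{20}+\partial_2F_{01})$, and cyclically. By Lemma~\ref{lem:lin}, the Fourier coefficient of $2S_0S_1S_2(\sd F)_{012}$ at $p$ is therefore $o(\sbb)$. So $\widehat{\sd F}(p)=o(\sbb/n^3)$.

\smallskip\noindent\emph{The curl of $J$.} We treat the component $(0,1)$. Let $\chi$ be as in Lemma~\ref{lem:frames}, with this $r$. Let $\kappa$ be the operator of averaging over $[0,r)^I$, and let $j_i$, $i\in I$, be the convolution operators given by the mean current of the paths in $\chi$. Then $\sum_ij_i\partial_i=\kappa-1$. At $p$, the multiplier of $\kappa$ has modulus of order $1$, and that of $j_i$ is $O(n)$. Consider
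\[
W(x)=\Im\big[\chi(x)^*\,U([x,x+re_0])\,\chi(x+re_0)\big]=\chi_0\wedge\chi_r\,,
\]
where $\chi_t$ is defined like $\psi_t$. We linearize $W$ in two different directions.

The sum of $\wedge$ along a closed polygon is invariant under translations of the polygon. So it is bounded by a constant times the squared diameter. For the quadrilateral $\chi_0,\chi_r,\psi_r,\psi_0$, this is $o(\sa)$ in $L^1$ by Lemma~\ref{lem:frames}(b,c). Together with Lemma~\ref{lem:area}, we get
\[
W=S_0O+o(\sa)\,,\qquad O=\psi_0\wedge\psi_1+\psi_1\wedge\chi_1-\psi_0\wedge\chi_0\,.
\]
The currents of the staircases cancel in $O$, and $O^{\rm lin}=\kappa J_0+\sum_ij_iF_{0i}$.

On the other hand, $W(x)$ depends only on a hyperplane normal to $e_1$. So Lemma~\ref{lem:lin} applies to $\partial_1W$ in the direction $1$, with
\[
(\partial_1W)^{\rm lin}=S_0\Big(F_{10}+\kappa\,\partial_0J_1+\sum_ij_i\,\partial_0F_{1i}\Big)\,.
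\]
Subtract the two expressions for $\partial_1W$, and use $\partial_0F_{1i}-\partial_1F_{0i}=(\sd F)_{01i}-\partial_iF_{01}$. We find that
\[
S_0\Big(\kappa\,(\sd J-F)_{01}+\sum_ij_i\,(\sd F)_{01i}\Big)
\]
has Fourier coefficient $o(\sa/n)$ at $p$. The Bianchi identity and $\sbb\lesssim\sa$ complete the proof.
\end{proof}

\section{The central limit theorem}\label{sec:CLT}

\begin{lemma}\label{lem:score}
Let $h$ be a low frequency 1-form with $\|\iota h\|\lesssim1$. There is a vector field $X$, with score $\mathsf s$, such that
\[
\|\mathsf s-\langle\sW,\iota h\rangle\|_2=o(1)\,,\qquad\big\|X\langle\sW,v\rangle-\langle\iota h,v\rangle\big\|_2=o(\|v\|)\quad\text{uniformly in }v\,.
\]
\end{lemma}

\begin{proof}
The exact, co-exact and constant parts of $h$ have orthogonal images under $\iota$. On the co-exact part, $\|\iota h\|^2\asymp(\alpha+\beta/n^2)\|h\|^2$. So by linearity it suffices to treat two cases: $h$ is exact, or $\beta<\infty$ and $h$ is a \emph{monomial}. A monomial is supported on the edges of one direction, where it is a vector $\tau\in\g$ times a product of sines and cosines of the coordinates.

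\smallskip\noindent\emph{Exact forms.} Write $h=\sd\lambda$ with $\|\lambda\|_\infty\lesssim\sa$. Let $X$ generate the flow $U_{xy}\mapsto e^{-t\lambda_x}U_{xy}e^{t\lambda_y}$, or $\phi_x\mapsto\phi_xe^{t\lambda_x}$ in the spin model. This flow preserves the Haar measure and the plaquette action, so $\mathsf s=\alpha\langle J,\sd\lambda\rangle$ exactly. For an edge $e$ and a plaquette $p$ at $x$,
\[
XJ_e=\Im(U_eh_e)+[J_e,\lambda_x]\,,\qquad XF_p=[F_p,\lambda_x]+O\Big(|U_p-1|\sum_{e\in p}|h_e|\Big)\,.
\]
The commutators contribute $O(\|\lambda\|_\infty\|v\|)$, by Lemma~\ref{lem:IR}. The other errors are $o(\|v\|)$, because $\|U_e-1\|_2=o(1)$, $\|U_p-1\|_2\lesssim\beta^{-1/2}$ and $\|h\|\lesssim\alpha^{-1/2}$.

\smallskip\noindent\emph{Monomials.} For a matrix $\psi$ close to $G$, the map $\xi\mapsto\Im(\psi^*\xi\psi)$ is invertible on $\g$. Let $\Xi(\psi)$ be its inverse, multiplied by a smooth left $G$-invariant cutoff which equals $1$ on an invariant neighborhood $\mathcal N$ of $G$. Then $\Xi$ is smooth with compact support, $\Xi(1)=1$, and $\Xi(g\psi)=\Ad(g)\Xi(\psi)$ for $g\in G$. Define $X$ by
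\[
XU_e=\xi_eU_e\,,\qquad\xi_e=\Xi(\Psi(x))\,h_e\quad\text{for }e=(x,x+e_\mu)\,.
\]
Thus $\xi_e=h_e+o(|h_e|)$ in $L^2$.

Consider a plaquette $p$ with sides $e=(x,x+e_\mu)$ and $e'=(y,y+e_\mu)$. Put $\xi=\xi_e$ and $\xi'=\Ad(U_{xy})\xi_{e'}=\Xi(U_{xy}\Psi(y))h_{e'}$. By Lemma~\ref{lem:frames}(d) and~\eqref{eq:regime}, $\|U_{xy}\Psi(y)-\Psi(x)\|_2=o(\sm)$. Hence, in $L^2$,
\begin{equation}\label{eq:curlxi}
\xi-\xi'=(\sd h)_p+o\big(|(\sd h)_p|+\sm|h_{e'}|\big)\,.
\end{equation}
Now $XJ_e=\Im(\xi_eU_e)$, and $XU_p=\xi U_p-U_p\xi'$ for the base corner $x$. For the other corners, this expression is conjugated by a matrix which is $1+o(1)$, up to an error $O((|h_e|+|h_{e'}|)|U_p-1|)$. Since $\beta^{-1/2}=o(\sm)$, the second assertion of the lemma follows from~\eqref{eq:curlxi}.

To bound the score, write $X=\sum_i\xi^i\nabla_i$ in an orthonormal frame of right invariant fields on the edges. Integration by parts gives
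\[
\bE\,\mathsf s^2=\sum_{i,j}\bE\Big[\xi^i\xi^j\,\nabla_i\nabla_j\mathcal H+\nabla_j\xi^i\,\nabla_i\xi^j-\xi^i\,[\nabla_i,\nabla_j]\xi^j\Big]\,.
\]
By~\eqref{eq:flow} with $k=d$, we have $\sum_j|\nabla_j\Psi(x)|^2\lesssim1$. The bracket $[\nabla_i,\nabla_j]$ vanishes unless $i$ and $j$ belong to the same edge. So the last two terms are $O(\|h\|^2)=o(1)$. The first term is the second derivative of $\mathcal H$ along $U_e\mapsto e^{t\xi_e}U_e$, with $\xi$ frozen. An edge contributes at most $\alpha|\xi_e|^2$ to it. A plaquette contributes
\[
-\beta\operatorname{Re}\tr\big(((\xi-\xi')^2+[\xi,\xi'])\,U_p\big)\le\beta|\xi-\xi'|^2+C\beta\,|\xi|\,|\xi-\xi'|\,|U_p-1|\,.
\]
By~\eqref{eq:curlxi}, we conclude that $\bE\,\mathsf s^2\le\|\iota h\|^2+o(1)$.

Let $\ell=\langle\sW,\iota h\rangle$. Lemma~\ref{lem:IR}, in the direction $\mu$, gives $\bE\ell^2\le\|\iota h\|^2+o(1)$. On the other hand, $\bE[\mathsf s\,\ell]=\bE[X\ell]=\|\iota h\|^2+o(1)$. Hence $\bE(\mathsf s-\ell)^2=o(1)$.
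\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:CLT}]
By Lemma~\ref{lem:IR} we may assume that $v$ has low frequency. Write $v=\iota h+(k,\sigma)$, where $(k,\sigma)$ is orthogonal to the range of $\iota$. Let $\ell=\langle\sW,\iota h\rangle$. By Lemma~\ref{lem:score}, uniformly for bounded $t$,
\[
\bE\big[\ell\,e^{it\ell}\big]=\bE\big[Xe^{it\ell}\big]+o(1)=it\,\|\iota h\|^2\,\bE e^{it\ell}+o(1)\,.
\]
Solving this differential equation gives $\bE e^{i\ell}=e^{-\|\iota h\|^2/2}+o(1)$.

It remains to show that $\langle\sW,(k,\sigma)\rangle\to0$ in $L^1$. If $\beta=\infty$, then $k$ is the sum of a co-exact and a constant form, and we use $\widehat{\sd J}(p)=o(\sa/n^2)$ and $\hat J(0)=o(\sa/n)$. If $\beta<\infty$, then $\sqrt\alpha\,k=-\sqrt\beta\,\sd^*\sigma$, so
\[
\langle\sW,(k,\sigma)\rangle=\sqrt\beta\,\langle F-\sd J,\sigma\rangle\,.
\]
The exact part of $\sqrt\beta\,\sigma$ has norm $O(n\sqrt\alpha)$. By Proposition~\ref{prop:maxwell}, it contributes $n\sqrt{\alpha|\La|}\cdot o(\sa/n^2)=o(1)$. The co-exact and constant parts are orthogonal to $\sd J$. By the same proposition, they contribute $\sqrt{\beta|\La|}\cdot o(\sbb/n^2)=o(1)$.
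\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
Take the vector field $X$ of Lemma~\ref{lem:score}. The bounds on $\mathsf s$ and $X\langle\sW,v\rangle$ follow from that lemma and Lemma~\ref{lem:IR}. Let $\vartheta$ be a smooth function of $\Psi(0)$ which is supported in $\mathcal N$ and equals $1$ near $G$. It tends to $1$ in probability by Lemma~\ref{lem:frames}(a). Since $|h|\lesssim\sa/n$, every frame satisfies $|X\psi|\lesssim\sa$. In particular, $|X\vartheta|\lesssim\sa$.

Write $P_\nu-1$ in place of $P_\nu$ in the definition of $Y_\nu$. The terms in which $X$ acts on a frame are $O(\sa\delta/n)$ in $L^2$, by Lemma~\ref{lem:frames}(b). By the equivariance of $\Xi$,
\[
XP_\nu(x)=\sum_{u=0}^{n_\nu-1}\Big(\Xi\big(U([x,x+ue_\nu])\,\Psi(x+ue_\nu)\big)h_\nu\Big)P_\nu(x)\,.
\]
Let $\psi=U(\gamma)\Psi(0)$, for a tame path $\gamma$ from $x$ to $0$. The arguments of $\Xi$ above, as well as $\psi^0(x)$ and $P_\nu(x)\psi^0(x)$, are all within $O(\delta)$ of $\psi$ in $L^2$. Where $\vartheta\ne0$ we have $\psi\in\mathcal N$, and so $\Im(\psi^*(\Xi(\psi)h_\nu)\psi)=h_\nu$. The total error is $O(\sa\delta/n)$, which is $o(\sbb/n)$ by~\eqref{eq:scales}.
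\end{proof}

\section{Matching with the spin model}\label{sec:match}

It remains to prove Proposition~\ref{prop:match}. Consider a sequence with $\alpha,n\to\infty$ that satisfies its hypothesis. This sequence is admissible, and
\begin{equation}\label{eq:window}
\frac{\alpha|\La|}\beta\to0\,,\qquad\frac\beta{\alpha^2|\La|}\to0\,.
\end{equation}
We show that $R/R^\infty=(1+o(1))c^{|\La|}$. Since $d\ge3$, we have $\sum_{p\ne0}[p]^{-2}\lesssim|\La|$. Hence every function on $\La$ satisfies
\begin{equation}\label{eq:sobolev}
\max_{x,y}|f(x)-f(y)|\lesssim\|\sd f\|\,.
\end{equation}

\subsection{Landau gauge}

Fix a large $M$. Let $\Omega$ be the set of $\g$-valued 1-forms with $\sd^*A=0$ and $\alpha\|A\|^2\le M^2$.

\begin{claim}\label{claim:landau}
The map $(A,\phi)\mapsto U_{xy}=\phi_x^*e^{A_{xy}}\phi_y$ is eventually injective on $\Omega\times\{\phi_0=1\}$. Its image has probability at least $1-C/M^2-o(1)$. Its Jacobian with respect to the Riemannian measures is uniformly $(1+o(1))\big(|\La|^{-1}\prod_{p\ne0}[p]^2\big)^{D/2}$.
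\end{claim}

\begin{proof}
By Lemma~\ref{lem:frames}(d) and~\eqref{eq:window}, $\bE\sum_{xy}|U_{xy}\Psi(y)-\Psi(x)|^2\lesssim1/\alpha$. Apply Markov's inequality, and then~\eqref{eq:sobolev} to the function $\operatorname{dist}(\Psi(x),G)$, recalling that $\Psi(0)=1+o(1)$. With the stated probability, this sum is at most a small constant times $M^2/\alpha$, and $\Psi$ is everywhere close to $G$. Let $\phi_x^*$ be the point of $G$ nearest to $\Psi(x)$. The nearest point projection is equivariant and Lipschitz, so $\phi_xU_{xy}\phi_y^*=e^{A_{xy}}$ with $\alpha\|A\|^2\le M^2/2$. Now minimize $\|A\|$ over $\phi$. The first order condition is $\sd^*A=0$. A constant conjugation then achieves $\phi_0=1$.

Suppose that $(A,\phi)$ and $(A',\phi')$ have the same image. By~\eqref{eq:sobolev}, $\phi\phi'^*=e^\lambda$ with $\lambda_0=0$ and $\|\lambda\|_\infty\lesssim\|\sd\lambda\|=o(1)$. Taylor's formula gives $A'-A=\sd\lambda+O(\|\lambda\|_\infty(|A|+|\sd\lambda|))$ on each edge. Pairing with $\sd\lambda$ gives $\|\sd\lambda\|^2\le o(1)\|\sd\lambda\|^2$, so $\lambda=0$.

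For the Jacobian, vary $A$ by $\xi$, and $\phi$ by $\lambda\phi$. Up to an isometry on each edge $e=(x,y)$, the variation of $U_e$ is
\[
(\xi+\sd\lambda)_e+\ad(A_e)\big(\lambda_x-\tfrac12\xi_e\big)+O\big(|A_e|^2(|\lambda_x|+|\xi_e|)\big)\,.
\]
The map $(\xi,\lambda)\mapsto\xi+\sd\lambda$ has the stated determinant. By~\eqref{eq:sobolev}, $\lambda_x$ and $\xi_e$ are bounded linear functions of $\xi+\sd\lambda$, and they act as scalars on $\g$. So the second term defines an operator with trace zero and Hilbert--Schmidt norm $O(\|A\|)$. The third defines an operator with trace norm $O(\|A\|^2)$. Together they change the determinant by a factor $1+O(\|A\|^2)$.
\end{proof}

Let $Z^\infty(A)$ be the partition function of the spin model with $\phi_x^*\phi_y$ replaced by $\phi_x^*e^{A_{xy}}\phi_y$.

\begin{claim}[\cite{BFS}]\label{claim:dia}
For every 1-form $A$, we have $Z^\infty(A)\le Z^\infty$.
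\end{claim}

\begin{proof}
Let $\mathcal K$ be the positive operator with kernel $\prod_xe^{-\alpha|\phi_x-\phi_x'|^2/2}$. It commutes with left translations. So $Z^\infty(A)=\tr\prod_t(\mathcal K^{1/2}v_t\mathcal K^{1/2}\,\mathcal U_t)$, where $v_t>0$ is the weight of the slice $\Sigma_t$ and $\mathcal U_t$ is unitary. By H\"older's inequality for traces, $Z^\infty(A)\le Z^\infty(A')$, where $A'$ repeats one slice of $A$ and vanishes on vertical edges. Repeat this in each direction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:match}}

Let $\mathbb G$ be the Gaussian measure on $\ker\sd^*$ with density proportional to $e^{-\|\iota A\|^2/2}$. Its normalizing constant is $c^{|\La|}(2\pi/\alpha)^{D/2}Z^{\sf G}$. By Claim~\ref{claim:landau} and the definition of $Z^{{\sf G},\infty}$,
\begin{equation}\label{eq:ratio}
\frac R{R^\infty}=\big(1+O(M^{-2})+o(1)\big)\,c^{|\La|}\int_\Omega e^{L_1(A)+L_2(A)}\,{\rm d}\mathbb G(A)\,,
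\end{equation}
where $c$ does not depend on $M$, and
\[
L_1(A)=\frac\beta2\Big(\|\sd A\|^2-\sum_p|(e^A)_p-1|^2\Big)\,,\qquad e^{L_2(A)}=e^{\alpha\|A\|^2/2}\,\frac{Z^\infty(A)}{Z^\infty}\,.
\]
The covariance of $\mathbb G$ has eigenvalues $C(p)=(\alpha+\beta[p]^2)^{-1}$. By~\eqref{eq:window}, $\sum_{p\ne0}C(p)=o(1/\alpha)$. In particular, $\mathbb G(\Omega)\ge1-C/M^2$. It suffices to show that $L_1$ and $L_2$ tend to zero in probability on $\Omega$, and that $e^{L_1+L_2}$ is bounded in $L^2(\Omega,\mathbb G)$. Indeed, the integral in~\eqref{eq:ratio} is then $\mathbb G(\Omega)+o(1)$, and we let $M\to\infty$.

\smallskip\noindent\emph{The Higgs term.} By Claim~\ref{claim:dia}, $L_2\le M^2/2$ on $\Omega$. We have $Z^\infty(A)/Z^\infty=\bE^\infty e^{\mathcal L(A)}$, where $\bE^\infty$ is the expectation in the spin model and
\[
\mathcal L(A)=\alpha\sum_{xy}\operatorname{Re}\tr\big((e^{A_{xy}}-1)\phi_y\phi_x^*\big)
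=-\alpha\langle A,\tilde J\rangle-\frac\alpha2\|A\|^2+O\Big(\alpha\sum_{xy}|A_{xy}|^2\big(|A_{xy}|+|\phi_x-\phi_y|\big)\Big)\,.
\]
Here $\tilde J_{xy}=\Im(\phi_y\phi_x^*)$ has the law of $-J$, by the symmetry $\phi\mapsto\phi^*$. The last term is $o(1)$ in $L^1$, uniformly on $\Omega$. The constant mode contributes $o(1)$ to $\alpha\langle A,\tilde J\rangle$, since $\hat J(0)=o(\sa/n)$ by Lemma~\ref{lem:zero}. By Lemma~\ref{lem:IR}, the other modes contribute a term with second moment $O(\alpha\sum_{p\ne0}C(p))=o(1)$. So $\mathcal L(A)+\frac\alpha2\|A\|^2\to0$ in probability, jointly in $A\in\Omega$ and $\phi$.

Moreover, $2\mathcal L(A)\le\mathcal L(2A)+CM^2$ on $\Omega$, so $\bE^\infty e^{2\mathcal L(A)}\le e^{CM^2}$ by Claim~\ref{claim:dia}. By uniform integrability, $L_2\to0$ in probability on $\Omega$.

\smallskip\noindent\emph{The Yang--Mills term.} We measure gradients and Hessians in the norm $\|\iota\cdot\|$, in which $\mathbb G$ is a standard Gaussian measure. Write $L_1=\beta Q_3+\beta Q_4$. Here $Q_3$ is a sum over plaquettes of $\sd A$ paired with a quadratic expression in $A$, and $Q_4$ is a sum of smooth plaquette terms which vanish to fourth order. Put $\eps=\beta/(\alpha^2|\La|)$, which tends to zero.

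The cubic $Q_3$ is invariant under lattice translations and reflections. So its mean gradient vanishes, and it lies in the third Wiener chaos. Its Fourier symbol is $O(|\La|^{-1/2}([p_1]+[p_2]+[p_3]))$. Since $\beta[p]^2C(p)\le1$,
\[
\int\big(|\beta Q_3|^2+|\beta\nabla Q_3|^2\big)\,{\rm d}\mathbb G\lesssim\frac{\beta^2}{|\La|}\sum_{p_1+p_2+p_3=0}[p_1]^2\,C(p_1)C(p_2)C(p_3)\lesssim\eps\,.
\]
Each $A_e$ has variance $O(1/(\alpha|\La|))$. On $\Omega$ we have $|\beta Q_4|\lesssim\beta\sum_e|A_e|^4$ and $|\beta\nabla Q_4|\lesssim\beta\alpha^{-1/2}(\sum_e|A_e|^6)^{1/2}$, and both bounds have mean $O(\eps)$. Thus $L_1$ and $|\nabla L_1|$ tend to zero in probability on $\Omega$.

Now let $\xi\in\ker\sd^*$ satisfy $\|\iota\xi\|=1$. Then $\|\partial_\mu\xi\|\le\beta^{-1/2}$ for each $\mu$, and $\|\xi\|_\infty\lesssim(\alpha|\La|)^{-1/2}$ by~\eqref{eq:sobolev} and~\eqref{eq:window}. In the Hessian of $Q_3$, we sum by parts so that no difference falls on $A$. This gives, on all of $\Omega$,
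\[
|\nabla^2L_1(\xi,\xi)|\lesssim\beta\,\|A\|\,\|\xi\|_\infty\max_\mu\|\partial_\mu\xi\|+\beta\,\|A\|^2\|\xi\|_\infty^2\lesssim M\sqrt\eps+M^2\eps=o(1)\,.
\]
The set $\Omega_0=\{A\in\Omega:|L_1|\le1,\ |\nabla L_1|\le1\}$ eventually has measure at least $1/2$. Let $\varrho(A)$ be the distance from $A$ to $\Omega_0$. Since $\Omega$ is convex, Taylor's formula gives $|L_1|\le1+\varrho+o(1)\varrho^2$ on $\Omega$. By Gaussian concentration, $\mathbb G(\varrho>t)\le e^{-t^2/2}$. Hence $\int_\Omega e^{2L_1}\,{\rm d}\mathbb G$ is bounded. This completes the proof of Proposition~\ref{prop:match}, and with it the proof of Theorem~\ref{thm:main}. \qed

\end{document}
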